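\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{thrmx}{Theorem}
\renewcommand{\thethrmx}{\Alph{thrmx}}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{rmk}[thrm]{Remark}
\newtheorem{exmp}[thrm]{Example}
\newtheorem{ques}[thrm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\nd}{nd}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\prim}{Prim}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathcal{E}}

\title[Hard Lefschetz theorems with base loci]{Hard Lefschetz theorems for line bundles with base loci, in arbitrary characteristic}
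\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hu, Shang and Xiao proved hard Lefschetz theorems and Hodge--Riemann relations for products of free line bundles on complex projective manifolds. We extend their theorem to line bundles which need be neither free nor nef, over any algebraically closed field. Freeness is replaced by a Hall--Rado type bound on the intersections of the base loci. In positive characteristic, hard Lefschetz holds on $\ell$-adic cohomology, and the Hodge--Riemann form is positive on every primitive algebraic class which is not numerically trivial. No standard conjecture is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is algebraically closed, and $\ell$ is a prime invertible in it. Varieties are integral and projective. A divisor is a $\QQ$-Cartier $\QQ$-divisor, written with the same letter as its class. Tate twists are trivialized.

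\subsection{Motivation}
Let $X$ be a smooth variety of dimension $n$, let $0\le k\le n$, and put $r=n-k$. Given divisors $L_1,\dots,L_r$ and $I\subset[r]=\{1,\dots,r\}$, write
\[
\Omega=L_1\cdots L_r,\qquad L_I=\sum_{i\in I}L_i .
\]
Over $\CC$, and for $p+q=k$, two properties are of interest. The second involves a further divisor $M$.
\begin{description}
\item[(HL)] $\Omega:H^{p,q}(X)\to H^{n-q,n-p}(X)$ is bijective.
\item[(HR)] $\mathrm{i}^{p-q}(-1)^{k(k-1)/2}\int\Omega\, u\,\bar u>0$ for all $0\neq u\in H^{p,q}(X)$ with $\Omega Mu=0$.
\end{description}

A free line bundle with associated morphism $\Phi$ is called \emph{$d$-lef} if $\dim\Phi(V)\ge d-2\codim V$ for all subvarieties $V$. Building on the theorem of de Cataldo--Migliorini on semismall maps \cite{dCM}, Hu, Shang and Xiao obtained the following.

\begin{thrm}[Theorem A of \cite{HSX}]\label{hsx}
Over $\CC$, let $L_1,\dots,L_r,M$ be free line bundles. If each $L_I$, $I\ne\emptyset$, is $(|I|+k)$-lef and $M$ is $k$-lef, then {\rm(HL)} and {\rm(HR)} hold.
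\end{thrm}

The closest later work is due to Hu \cite{Hu}. For semiample line bundles over $\CC$, he shows that only subvarieties of codimension at most $k/2$ matter, proves a converse, and describes the first nonzero kernel. He also treats nef classes when $p=q=1$, proving a conjecture studied in \cite{HX23}. Hall--Rado criteria for nef operators on abstract Lefschetz modules were given by Li--Zheng \cite{LZ} and in \cite{Hu}, and complex tori were treated in \cite{HX22}. In these results all the factors are nef, and the Hodge--Riemann relations for ample classes come from Hodge theory or are taken as an axiom.

\begin{ques}\label{ques}
What remains of Theorem \ref{hsx} if the $L_i$ have base points, and may be negative on some curves? What remains in positive characteristic?
\end{ques}

\subsection{The main result}
We measure the failure of freeness as follows.

\begin{defn}
Let $B\subsetneq X$ be closed. A \emph{nef part of a divisor $L$ outside $B$} is a nef divisor $P=\mu^*L-F$. Here $\mu:X'\to X$ is a morphism of varieties which is an isomorphism over $X\setminus B$, and $F$ is a divisor supported in $\mu^{-1}(B)$.
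\end{defn}

A nef divisor is its own nef part, with $B=\emptyset$. The moving part of a linear system is a nef part outside the base locus.

Fix a nef part $P_i$ of each $L_i$ outside $B_i$, and put $B_I=\bigcap_{i\in I}B_i$, with $\codim\emptyset=\infty$. We regard all the $P_i$ as divisors on the main component $\bar X$ of the fibre product of their models. For $V\not\subset\bigcup B_i$, let $\bar V\subset\bar X$ be the strict transform. We write $\nd$ for numerical dimension. Given an integer $m\geq0$, consider the following conditions.
\begin{enumerate}
\item[(a)] $\codim B_I\ge |I|+\max\{m,1\}$ for every $I\neq\emptyset$.
\item[(b)] $\nd(P_I|_{\bar V})\ge |I|+k-2\codim V$ for every $I\neq\emptyset$ and every subvariety $V$ with $\codim V\le m$.
\item[(c)] $M$ is nef, and $\nd(M|_V)\ge k-2\codim V$ for every subvariety $V$ with $\codim V\le m-1$.
\end{enumerate}

\begin{thrmx}\label{main}
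Let $X$ be a smooth variety of dimension $n$ over any algebraically closed field. Let $L_1,\dots,L_{n-k}$ be divisors with nef parts as above.
\begin{enumerate}
\item If {\rm(a), (b)} hold with $m=\lfloor k/2\rfloor$, then
\[
\Omega:H^k(X,\QQ_\ell)\longrightarrow H^{2n-k}(X,\QQ_\ell)
\]
is bijective.
\item If $k=2m$ and {\rm(a), (b), (c)} hold, then every algebraic $\QQ$-cycle $v$ of codimension $m$ with $\Omega Mv=0$ in cohomology satisfies
\[
(-1)^m\,\Omega\cdot v\cdot v\ge0 .
\]
Equality holds if and only if $v$ is numerically trivial.
\item Over $\CC$, let $p+q=k$ and $m=\min\{p,q\}$. Then {\rm(a), (b)} imply {\rm(HL)}, and {\rm(a), (b), (c)} imply {\rm(HR)}.
\end{enumerate}
\end{thrmx}

Theorem \ref{hsx} follows from (3) by taking all $B_i$ empty. For arbitrary linear systems, (b) is the lef inequality for the associated rational maps, so freeness is simply replaced by (a); see Example \ref{linsys}. The bound in (a) cannot be lowered by one, for any $m\ge1$ and $r\ge 1$ (Example \ref{sharp}).

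\begin{rmk}
For ample divisors, (2) is the inequality in Grothendieck's standard conjecture of Hodge type \cite{Gro}. In positive characteristic, see \cite{Anc} for abelian fourfolds, the preprint \cite{OAI} for abelian varieties, and \cite{LP} for projectivized toric vector bundles. We need the ample case on all smooth varieties as an input, and we include a full proof in Section \ref{sec ample}.
\end{rmk}

\begin{rmk}
We do not prove that a numerically trivial primitive class is zero in cohomology. Thus (2) falls short of Grothendieck's formulation by exactly this case of his conjecture D. Nor do we treat non-projective K\"ahler manifolds.
\end{rmk}

Section \ref{sec partial} contains the examples and an estimate for numerical dimensions. Section \ref{sec ample} derives the Hodge--Riemann inequality for ample divisors from Deligne's hard Lefschetz theorem; it is not needed for part (3). Section \ref{sec support} shows that a class killed by a nef divisor comes from subvarieties on which that divisor is degenerate. Theorem \ref{main} is proved in Section \ref{sec proof}.

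\section{Partial positivity for divisors with base loci}\label{sec partial}

For a nef divisor $L$ on a variety $V$, $\nd(L)$ is the largest $\nu$ with $L^\nu A^{\dim V-\nu}>0$, where $A$ is any ample divisor. It is unchanged by pull-back along a surjective morphism, and it does not decrease when a nef divisor is added. For a free divisor it is the dimension of the image of the associated morphism. Projective bundles parametrize quotients.

\begin{lem}\label{torus}
Let $P_1,\dots,P_s$ be nef line bundles on a variety $W$, and let $\zeta$ be the tautological class of $\PP(\bigoplus P_i)$. Let $Z\subset\PP(\bigoplus P_i)$ be a subvariety with image $V\subset W$. Then there is a nonempty $I\subset[s]$ with
\[
\dim Z=\dim V+|I|-1,\qquad \nd(\zeta|_Z)\ge\nd(P_I|_V)+|I|-1 .
\]
\end{lem}

\begin{proof}
The torus $\mathbb G_m^s$ acts on the fibres. Take limits of $Z$ under its $s$ factors in turn. This gives an effective cycle, rationally equivalent to $Z$, whose components are invariant and whose support maps onto $V$. A component which maps onto $V$ has the form $Z_0=\PP(\bigoplus_{i\in I}P_i|_V)$. This proves the first formula. Since $\zeta$ is nef, $\nd(\zeta|_Z)\ge\nd(\zeta|_{Z_0})$.

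Let $\nu=\nd(P_I|_V)$. The push-forward of $\zeta^{\nu+|I|-1}\cdot Z_0$ to $V$ is the sum of all monomials of degree $\nu$ in the $P_i$, $i\in I$. It has positive degree with respect to an ample divisor, because $P_I^\nu$ does. The inequality follows.
\end{proof}

\begin{exmp}\label{linsys}
Choose a nonempty linear system in a multiple of each $L_i$, with base locus $B_i$ and rational map $\Phi_i$. Blowing up the base ideal gives a nef part. With $\Phi_I=(\Phi_i)_{i\in I}$, condition (b) reads
\[
\dim\Phi_I(V)\ge|I|+k-2\codim V\qquad\text{for }\codim V\le m .
\]
If $B_i$ is the augmented base locus of $L_i$, we may choose $\Phi_i$ to embed $X\setminus B_i$. Then (b) follows from (a).
\end{exmp}

\begin{exmp}\label{sharp}
Let $m,r\ge1$, $k=2m$ and $m\le b<n$. Let $X=\PP(\mathcal O\oplus\mathcal O(1)^{\oplus b})$ over $\PP^{n-b}$, with tautological class $\xi$ and hyperplane class $h$. The free system $|\xi|$ contracts a section $B\cong\PP^{n-b}$ with normal bundle $\mathcal O(-1)^{\oplus b}$, and embeds its complement. The system $|\xi-h|$ has base locus $B$.

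Take $L_1=2\xi-h$, $B_1=B$, $M=\xi$, and $L_2,\dots,L_r$ ample. Then (c) holds, and (b) holds for all $V\not\subset B$. If $b\ge m+1$, Theorem \ref{main} applies, although $L_1|_B=-h$. If $b=m$, the class $v=[B]$ satisfies $Mv=0$ and
\[
(-1)^m\,\Omega\cdot v\cdot v=-\int_Bh^{m+1}L_2\cdots L_r<0 .
\]
\end{exmp}

\section{The Hodge--Riemann inequality for ample divisors}\label{sec ample}

In this section varieties are smooth, and cohomology has coefficients in $K=\overline\QQ_\ell$. We use the weak Lefschetz theorem and Deligne's theorem \cite[4.1.1]{Del}: if $A$ is ample on $W$ and $d=\dim W$, then $A^j:H^{d-j}(W)\to H^{d+j}(W)$ is bijective.

We give $H^i(W)$ the weight $i-d$. Let $\Lambda=\Lambda_A$ be the operator of degree $-2$ such that $[A,\Lambda]$ is multiplication by the weight. It is self-adjoint for the Poincar\'e pairing. Put $w=e^Ae^{-\Lambda}e^A$. If $u$ is primitive of weight $-j$, then
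\begin{equation}\label{sl2}
\Lambda A^au=a(j-a+1)A^{a-1}u,\qquad w\,\frac{A^au}{a!}=(-1)^a\frac{A^{j-a}u}{(j-a)!}.
\end{equation}

We shall also use Hironaka's counting of constants, in the form of \cite[Lemma 3.1]{KV}; compare \cite[Section 3]{HSX}.

\begin{lem}\label{finite}
Let $Y\to W$ have fibres of dimension at most $s<\dim Y$, and let $A_1,\dots,A_s$ be ample on $Y$. A general complete intersection of sufficiently divisible multiples of the $A_i$ is smooth, connected and finite over $W$.
\end{lem}

\begin{proof}
Containing a given positive dimensional subvariety imposes at least $e+1$ conditions on hypersurfaces of degree $e$. So for $e\geq\dim W$, a general one contains no positive dimensional component of any fibre. Repeat this $s$ times and apply Bertini's theorem.
\end{proof}

\subsection{A ring of eigenvalues}

\begin{defn}
Let $x_1,\dots,x_s$ be endomorphisms of a $K$-vector space $T\ne0$. A \emph{presentation} of $(x_i)$ consists of a variety $W$ of dimension $d\ge1$, an embedding $T\subset H^{d-1}(W)$, an ample divisor $A$ and divisors $\xi_i$ such that
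\[
A^2u=0,\qquad \xi_iu=A\,x_i(u)\qquad(u\in T).
\]
If one exists, we say that $(x_i)$ is \emph{presented}.
\end{defn}

Rational linear combinations of the $x_i$ and the identity may be added to a presented family. We construct presentations by \emph{cutting}. Suppose that $T\subset H^{d-j}(W)$, that $\Theta$ is a product of $j-1$ ample divisors, and that
\begin{equation}\label{cut}
\Theta A^2u=0,\qquad \Theta\xi_iu=\Theta A\,x_i(u)\qquad(u\in T).
\end{equation}
Let $Y$ be a smooth complete intersection of multiples of the factors of $\Theta$. Restriction to $Y$ is injective in degrees at most $\dim Y$, and the Gysin map is injective in degrees above $\dim Y$. So we obtain a presentation on $Y$, provided that $A|_Y$ is ample.

\begin{lem}\label{sum}
Let $(x_i)$ and $(y_i)$, $1\le i\le s$, be presented on $T$ and $T'$ by $(W,A,\xi_i)$ and $(W',A',\xi'_i)$.
\begin{enumerate}
\item For rational $0<\theta<1$, the family $(\theta x_i\otimes1+(1-\theta)1\otimes y_i)$ is presented by $A+A'$ and $\xi_i+\xi_i'$ on a hypersurface of $W\times W'$.
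\item The endomorphism $z=\sum x_i\otimes y_i$ is presented.
\end{enumerate}
\end{lem}

\begin{proof}
Any product of two of the divisors $A,\xi_i$ kills $T$, and likewise for $T'$. So (1) follows by cutting with $\Theta=(1-\theta)A+\theta A'$.

For (2), work on $W\times W'\times\PP^{2s-1}$, with hyperplane class $\zeta$. For small rational $\epsilon>0$, let $\Theta$ be the product of the $2s$ ample divisors $A+A'+\zeta\pm\epsilon(\xi_i+\xi'_i)$. Put $\beta=AA'\zeta^{2s-1}$. For $u\in T\otimes T'$, expansion gives
\[
\Theta(A+A')^2u=0,\quad \Theta(A+A')u=4s\,\beta u,\quad \Theta\zeta u=\beta\,(4s^2-2s-2\epsilon^2z)u .
\]
By Lemma \ref{finite}, we can cut so that $A+A'$ becomes ample.
\end{proof}

Let $\EE\subset K$ be the set of scalars presented on a line $T$. For $x\in\EE$, let $\|x\|$ be the infimum of the rational $c>0$ such that $cA\pm\xi$ are ample in some presentation of $x$.

\begin{prop}\label{ring}
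The set $\EE$ is a $\QQ$-subalgebra of $K$, and there is a ring homomorphism $\chi:\EE\to\RR$.
\end{prop}

\begin{proof}
\textbf{Step 1.} Taking $W=\PP^1$ gives $\QQ\subset\EE$ and $\|1\|\le1$. Clearly $\|qx\|=|q|\,\|x\|$ for $q\in\QQ$. By Lemma \ref{sum}(1), $\EE$ is a vector space and its open unit ball is convex. Hence $\|\cdot\|$ is a seminorm.

Let $\|x\|<c<1$ with $c$ rational, and choose a presentation with $T=Ku$ and $cA\pm\xi$ ample. Then $A_1=A+\xi$ is ample, so $(1+x)Au=A_1u\ne0$ by hard Lefschetz. Thus $x\ne-1$, which shows that $\|1\|=1$. The pair $(A_1,\xi)$ presents $x/(1+x)$, and $cA_1\pm(1-c)\xi$ are ample. Therefore
\begin{equation}\label{inverse}
\Big\|\frac{x}{1+x}\Big\|\le\frac c{1-c}.
\end{equation}
If $\|x\|<1/4$, it follows that
\[
y=\frac12\Big(\frac x{1-x}-\frac x{1+x}\Big)=\frac{x^2}{1-x^2}
\]
lies in $\EE$ and has norm less than $1/3$. By \eqref{inverse} again, $x^2=y/(1+y)$ lies in $\EE$ and has norm at most $1/2$. By scaling and polarization, $\EE$ is a ring and $\|xx'\|\le16\|x\|\|x'\|$.

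The completion of $\EE$ is thus a nonzero commutative real Banach algebra, for an equivalent norm. By the Gelfand--Mazur theorem there is a homomorphism $\chi:\EE\to\CC$ with $|\chi(x)|\le C\|x\|$ for some constant $C$.

\textbf{Step 2.} We show that $\chi$ is real. Keep the notation above with $c=1/2$, and scale so that $A$ and $A_1$ are integral. Put $\lambda=1+x$ and $h_j(\lambda)=1+\lambda+\dots+\lambda^j$.

On $W^j$, let $a$ and $a_1$ be the sums of the pull-backs of $A$ and $A_1$, and let $U=u^{\otimes j}$. Then $a_1U=\lambda aU$ and $a^{j+1}U=0$. The tautological class $\zeta$ of $\PP(a\oplus a_1)$ is ample, and $U$ has weight $-j-1$ on this bundle. The relation $(\zeta-a)(\zeta-a_1)=0$ gives
\[
\zeta^{j+2}U=0,\quad \zeta^{j+1}U=h_j(\lambda)\,a^j\zeta U,\quad \zeta^jaU=h_{j-1}(\lambda)\,a^j\zeta U .
\]
By hard Lefschetz, $h_j(\lambda)\ne0$. After cutting with $\zeta^j$, the pair $(\zeta,a)$ presents $h_{j-1}(\lambda)/h_j(\lambda)$. The divisors $2\zeta\pm a$ are ample, because $2A\pm A$ and $2A_1\pm A$ are. Hence
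\begin{equation}\label{roots}
|h_{j-1}(1+\chi(x))|\le2C\,|h_j(1+\chi(x))|\qquad(\|x\|<1/2,\ j\ge1).
\end{equation}

Suppose that $\chi(x_0)\notin\RR$. The elements $x=q+q'x_0$, with $q,q'$ small and rational, have norm less than $1/2$. Their images under $\chi$ are dense in a neighbourhood of $0\in\CC$. For large $j$ we can therefore let $1+\chi(x)$ tend to $e^{2\pi\mathrm i/(j+1)}$. This is a root of $h_j$ and not of $h_{j-1}$, contradicting \eqref{roots}.
\end{proof}

We fix $\chi$ from now on.

\subsection{Positivity of traces}
For a matrix $b$ of noncommutative polynomials over $\QQ$, let $b^*$ be obtained by transposing and reversing all words. The next proof uses the linearization trick familiar from \cite{HT}.

\begin{prop}\label{trace}
Let $(x_i)$ be presented on $T$. For every noncommutative polynomial $b$ over $\QQ$, the trace of $b^*(x)b(x)$ lies in $\EE$, and its image under $\chi$ is nonnegative.
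\end{prop}

\begin{proof}
Call an endomorphism \emph{real} if its characteristic polynomial lies in $\EE[z]$ and has only real roots after applying $\chi$. A presented endomorphism is real, since each eigenvalue is presented on an eigenline. We claim that every $N\times N$ matrix $b=b^*$ gives a real endomorphism of $T^N$. The proposition follows by taking the trace of the square of $\left(\begin{smallmatrix}0&b^*\\b&0\end{smallmatrix}\right)$.

First let $\deg b\le1$, so that $b=\sum_{i\ge0}x_i\otimes S_i$ with $x_0=1$ and rational symmetric $S_i$. We may assume $N\ge2$. By Lemma \ref{sum}(2), it suffices to present $(S_i)$. Let $E$ be an elliptic curve, and let $\alpha,\beta\in H^1(E)$ have product the class of a point. For a rational symmetric matrix $S$, the class $\theta_S=\sum S_{ij}\alpha_i\beta_j$ on $E^N$ is a divisor class: it is a rational combination of pull-backs of a point under homomorphisms $E^N\to E$. The class $\theta=\theta_1$ is ample. For $u$ in the span of the $\alpha_i$,
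\[
\theta^Nu=0,\qquad (N-1)\,\theta^{N-2}\theta_S\,u=\theta^{N-1}(\tr S-S)u .
\]
The map $S\mapsto\tr S-S$ is bijective on symmetric matrices, so cutting gives the required presentation.

Now let $\deg b\ge2$. Write $b=b_0+c^*d+d^*c$, where $b_0=b_0^*$ and the rectangular matrices $c,d$ all have smaller degree than $b$. Put
\[
\tilde b=\begin{pmatrix}b_0&c^*&d^*\\c&0&-1\\d&-1&0\end{pmatrix},\qquad G=\operatorname{diag}(1,\epsilon,\epsilon).
\]
By induction, $G^{-1}\tilde bG^{-1}$ is real for every rational $\epsilon\ne0$. So for these $\epsilon$, the polynomial $\det(zG^2-\tilde b)$ lies in $\EE[z]$, and its image under $\chi$ has only real roots. By interpolation it lies in $\EE[z,\epsilon]$. At $\epsilon=0$ it equals $\pm\det(z-b)$. Hurwitz's theorem now shows that $b$ is real.
\end{proof}

\begin{lem}\label{wedge}
Let $W$ have even dimension $d>0$, and let $A$ be ample. For divisors $\xi_i$, the family of operators $D_{\xi_i}=[\xi_i,\Lambda_A]$ on $H^d(W)$ is presented.
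\end{lem}

\begin{proof}
Let $H=H^*(W)$ and $N=\dim H^{<d}$, and let $\omega$ generate $\bigwedge^NH^{<d}$. Exterior powers are those of ordinary vector spaces. We view $\bigwedge^{N}H$ inside $H^{\otimes N}=H^*(W^N)$, and similarly for $N+1$. A divisor on $W$ acts through the sum of its pull-backs, hence as a derivation, and so does $\Lambda$.

The lowest weight spaces of the $\mathfrak{sl}_2$-modules $\bigwedge^NH$ and $\bigwedge^{N+1}H$ are $K\omega$ and $\omega\wedge H^d$. Both have the same weight $-j<0$. Let $T$ be either one, and let $u\in T$. Write $\xi u=u_0+Au_1$ with $u_1\in T$ and $u_0$ primitive ($u_0=0$ if $j=1$). Then $D_\xi u=-\Lambda\xi u=-ju_1$, so
\[
A^{j+1}u=0,\qquad A^{j-1}\xi u=-\tfrac1jA^jD_\xi u .
\]
By cutting, $(D_{\xi_i}|_T)$ is presented. On $K\omega$ these operators are scalars $c_i$. On $\omega\wedge H^d\cong H^d$ they are $D_{\xi_i}+c_i$. Apply Lemma \ref{sum}(1) to $(D_{\xi_i}+c_i)$ and $(-c_i)$.
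\end{proof}

\subsection{Motivated classes}
We use a version of Andr\'e's motivated classes \cite{And}. Let $C(W,A)$ be the smallest $\QQ$-subspace of $H^*(W)$ which contains $1$ and is stable under $\Lambda_A$ and under multiplication by algebraic classes. On a product,
\[
[[A,\Lambda_{A+A'}],\Lambda_{A+A'}]=-2\Lambda_A\otimes1 .
\]
So $C(W\times W',A+A')$ is stable under $\Lambda_A\otimes 1$, and it contains $C(W,A)\otimes1$.

Call $u\in H^*(W)$ \emph{motivated} if $u\otimes1\in C(W\times Y,A+A_Y)$ for some polarized variety $(Y,A_Y)$. These classes form a graded $\QQ$-vector space which is stable under $\Lambda_A$. If $\Gamma$ is an algebraic class on $W\times W'$, then on $W\times W'\times Y$ the class
\[
\Lambda_A^{\dim W}\big(\Gamma\cdot(u\otimes1\otimes1)\big)
\]
is a nonzero rational multiple of $1\otimes\Gamma_*u\otimes1$. So $\Gamma_*u$ is motivated, for any polarization of $W'$. In particular, the notion does not depend on $A$, and it is stable under pull-back and push-forward.

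\begin{thrm}\label{ample}
Let $A$ be ample on $W$, let $d=\dim W$, and let $u\in H^{2p}(W)$ be motivated and primitive. Then $(-1)^p\int A^{d-2p}u^2$ lies in $\EE$, and its image under $\chi$ is nonnegative.
\end{thrm}

\begin{proof}
\textbf{Step 1.} Replacing $(W,u)$ by $(W\times Y,u\otimes1)$ multiplies the integral by a positive rational number. So we may assume that $u\in C(W,A)$ and that $d$ is odd.

The finitely many algebraic classes used to build $u$ are rational polynomials in Chern classes of vector bundles. Apply Lemma \ref{finite} to the fibre product of their flag bundles. We obtain a smooth finite cover of $W$ on which these classes are polynomials in divisors. Pull-back to the cover commutes with $A$ and preserves weights, so it commutes with $\Lambda_A$. Thus we may assume that $u$ is a rational combination of words in $\Lambda_A$ and finitely many divisors, applied to $1$.

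\textbf{Step 2.} Write $h=A$. For odd $j=2a+1\le d$, let $T_j$ be the primitive part of $H^{d-j}(W)$. Let $\mathbf P=\PP(\mathcal O\oplus\mathcal O(ch))$, with $ch$ integral and tautological class $\zeta$. For rational $0<t<1$, put $\eta=t(2\zeta/c-h)$. Then $L=h+\eta$ is ample, and
\[
H^{\mathrm{even}}(\mathbf P)=\bigoplus_jT_j\otimes_\QQ R_j,\qquad R_j=\QQ[h,\eta]/(h^{j+1},\ \eta^2-t^2h^2).
\]
The sum is orthogonal. Up to a positive rational factor, the Poincar\'e pairing on the $j$-th summand is the product of $\int_Wh^jvv'$ with the pairing on $R_j$ normalized by $\int h^j\eta=1$.

From now on $\Lambda$, $w$ and $D_\xi$ refer to $L$. Give $H^{d+1}(\mathbf P)$ the form $\langle x,x'\rangle=\int x\cdot wx'$. Each $D_\xi$ is skew for the Poincar\'e pairing. It anticommutes with $w$, since it has weight zero in the $\mathfrak{sl}_2$-module of highest weight two generated by $\xi$. So $D_\xi$ is self-adjoint for $\langle\ ,\ \rangle$.

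\textbf{Step 3.} We diagonalize $D_h$. In $R_j$,
\[
I_i:=\int L^ih^{j+1-i}=\frac{(1+t)^i-(1-t)^i}{2t}.
\]
The element $y=h-(I_j/I_{j+1})L$ is primitive, and
\[
\int L^{j-1}y^2=I_{j-1}-\frac{I_j^2}{I_{j+1}}=-\frac{(1-t^2)^{j-1}}{I_{j+1}} .
\]
The middle degree of $R_j$ has the orthogonal basis $L^{a+1}$, $L^ay$. By \eqref{sl2}, the form $(-1)^{a+1}\langle\ ,\ \rangle$ is positive definite there, and $D_hL^{a+1}=(j+1)L^ay$. Skewness then shows that the eigenvalues of $D_h$ on this plane are $\pm\sigma_j$, where
\[
\sigma_j=\frac{(j+1)(1-t^2)^a}{I_{j+1}}=\frac{(1-t^2)^a}{\sum_i\binom j{2i}t^{2i}/(2i+1)} .
\]
These numbers are rational, positive and strictly decreasing in $j$. Let $e_j$ be a rational eigenvector for $-\sigma_j$. The spectral projector $\pi_j$ onto $T_j\otimes e_j$ is a rational polynomial in $D_h$.

\textbf{Step 4.} Let $\xi$ be a divisor on $W$ and $v\in T_j$. Since $h^{j+1}\xi v=0$, the Lefschetz decomposition of $\xi v$ has the form
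\[
\xi v=\xi^{(0)}v+h\,\xi^{(1)}v+h^2\xi^{(2)}v,\qquad \xi^{(i)}:T_j\to T_{j+2i-2}.
\]
The operators $\Lambda$ and $D_h$ act only on the factors $R_j$. Therefore
\[
\pi_{j+2i-2}\,D_\xi\,(v\otimes e_j)=c_{ij}(t)\ \xi^{(i)}v\otimes e_{j+2i-2},
\]
with $c_{ij}(t)\in\QQ$ independent of $\xi$ and $v$.

The structures on $R_j$ extend continuously to $t=0$. There $R_j$ is a tensor product of two $\mathfrak{sl}_2$-modules, and we may take $e_j=h^a\eta$. By \eqref{sl2}, $c_{ij}(0)=a(a+2)-(a+i)^2$. This is nonzero unless $a=i=0$, in which case there is no $\xi^{(0)}$. Fix $t$ so small that all the relevant $c_{ij}(t)$ are nonzero.

Let $T'_j\subset T_j$ be the $\QQ$-span of the classes obtained from $1\in T_d$ by the maps $\xi^{(i)}$. The space $\sum_j\QQ[h]T'_j$ is stable under divisors and $\Lambda_h$. By Step 1, $u\in T'_j$ for $j=d-2p$. Hence there is a rational noncommutative polynomial $b$ in the operators $D_\xi$ with
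\[
b=b\,\pi_d,\qquad b(1\otimes e_d)=u\otimes e_j .
\]
The projector $\pi_d$ is self-adjoint of rank one, so
\[
\tr(b^*b)=\frac{\langle u\otimes e_j,u\otimes e_j\rangle}{\langle1\otimes e_d,1\otimes e_d\rangle}.
\]
By Step 3, this is a positive rational multiple of $(-1)^p\int h^ju^2$. Lemma \ref{wedge} and Proposition \ref{trace} complete the proof.
\end{proof}

\section{The support of the kernel of a nef divisor}\label{sec support}

\subsection{Lefschetz modules}
We follow the terminology of \cite{AHL}. Let $U=\bigoplus_{i=0}^dU^i$ be a finite dimensional real vector space with a symmetric form $Q$, which pairs $U^i$ perfectly with $U^{d-i}$ and vanishes in other degrees. Suppose that a finite dimensional real vector space acts on $U$ by commuting self-adjoint operators of degree one. Fix a nonempty open convex cone in it. Its elements are called ample, and those of its closure nef.

Then $U$ is a \emph{Lefschetz module of degree $d$} if the following hold for every ample $\omega$ and $2i\le d$: the map $\omega^{d-2i}:U^i\to U^{d-i}$ is bijective, and $(-1)^iQ(x,\omega^{d-2i}x)>0$ for $0\ne x\in U^i\cap\ker\omega^{d-2i+1}$.

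We quote two results. The first is the descent lemma (\cite[Lemma 1.16]{CKS}, \cite[Theorem 3.2]{Cat}, \cite[Lemma 4.5]{AHL}). The second is \cite[Corollary 1.11]{AHL}, applied to the subalgebra generated by $L$.

\begin{thrm}\label{quoted}
Let $U$ be a Lefschetz module of degree $d$, and let $L$ be nef. The following are Lefschetz modules for the same cone:
\begin{enumerate}
\item $U/\ker L$ with the form $Q(x,Ly)$, of degree $d-1$;
\item for $a\ge0$, the space
\[
U_{L,a}=\ker L^{a+1}\big/(\ker L^a+L\ker L^{a+2})
\]
with the form $Q(x,L^ay)$, of degree $d-a$.
\end{enumerate}
\end{thrm}

The space $U_{L,a}$ records the generators of the Jordan blocks of $L$ of size $a+1$. It is functorial in $U$, and $L$ acts on it by zero. The next lemma is a variant of an argument used for the local invariant cycle theorem \cite{GN}.

\begin{lem}\label{negative}
Let $U,U'$ be Lefschetz modules of degrees $d,d-1$ for the same cone. Let $\rho:U\to U'$ be a module map of degree zero, with adjoint $\gamma$. If $\gamma\rho=-A$ with $A$ nef, then $U=\im\gamma+\ker A$.
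\end{lem}

\begin{proof}
Let $\bar\rho:U\to U'\oplus U/\ker A$ be given by $\rho$ and the projection. Its adjoint is $\bar\gamma=(\gamma,A)$, so $\bar\gamma\bar\rho=0$.

Fix an ample class, with its operators $\Lambda$ and $w$. By \eqref{sl2}, $(-1)^iQ(x,wy)$ is an inner product in degree $i$ on both modules. Let $\dagger$ denote adjoints for these inner products. The maps $\bar\rho$ and $\bar\gamma$ are highest weight vectors of weight one. Hence $[\Lambda,\bar\rho]=\pm w^{-1}\bar\rho w=\pm\bar\gamma^\dagger$, and likewise $[\Lambda,\bar\gamma]=\pm\bar\rho^\dagger$. The equation $[\Lambda,\bar\gamma\bar\rho]=0$ becomes $\bar\rho^\dagger\bar\rho=\pm\bar\gamma\bar\gamma^\dagger$. Thus $\ker\bar\rho=\ker\bar\gamma^\dagger$, and this space meets $\im\bar\gamma$ only in zero.

We have $\ker\bar\rho=\ker\rho$ and $\im A\subset\im\bar\gamma$. So $\ker\rho\cap\im A=0$. Take orthogonal complements for $Q$.
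\end{proof}

\subsection{Lefschetz theories}

\begin{defn}
A \emph{Lefschetz theory of level $\delta\ge0$} assigns to every smooth variety $Y$ a Lefschetz module $N(Y)$ of degree $\dim Y-\delta$ for the real ample cone of $Y$ (zero if $\dim Y<\delta$). We require the following.
\begin{itemize}
\item The action of divisors extends to a graded self-adjoint action of the Chow ring of $Y$.
\item There are functorial pull-backs $f^*$ of degree zero, compatible with these actions.
\item Their adjoints $f_*$ satisfy $f_*(z\cdot f^*u)=f_*z\cdot u$ for every cycle $z$.
\end{itemize}
\end{defn}

Over $\CC$, classical Hodge theory gives the example
\begin{equation}\label{hodge}
N^i(Y)=H^{i+\delta,i}(Y),\qquad Q(u,v)=\operatorname{Re}\Big(\mathrm i^\delta(-1)^{\delta(\delta-1)/2}\int u\,\bar v\Big).
\end{equation}

Over any field, fix a smooth polarized variety $(S,A_S)$ and $0\le b\le\dim S$. Let $\delta\in\{0,1\}$ have the parity of $b$. Let $\tilde N^i(Y)$ be the space of motivated classes on $Y\times S$ which lie in $H^{2i+\delta}(Y)\otimes\prim^b(S)$, and put
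\[
\tilde Q(u,v)=(-1)^{(b+\delta)/2}\int_{Y\times S}A_S^{\dim S-b}uv .
\]

\begin{prop}\label{theory}
The form $\tilde Q$ takes values in $\EE$. The quotients $N_{S,b}(Y)$ of $\tilde N(Y)\otimes_\QQ\RR$ by the radical of $Q=\chi\circ\tilde Q$ form a Lefschetz theory of level $\delta$.
\end{prop}

\begin{proof}
Let $A$ be a rational ample divisor on $Y$. Both $A$ and $\Lambda_A$ act on $\tilde N(Y)$ and are self-adjoint. An $A$-primitive element is primitive for $A+A_S$, so Theorem \ref{ample} applies to it. By the Lefschetz decomposition, $\tilde Q$ takes values in $\EE$, and $Q$ has the required sign, in the weak sense, on primitive elements.

Gram determinants of size greater than $\dim H^*(Y\times S)$ vanish, so the quotient is finite dimensional. Pull-backs, push-forwards, cycles and $\Lambda_A$ have adjoints, so they descend to the quotient. The quotient is therefore an $\mathfrak{sl}_2$-module. Its primitive forms are semidefinite and nondegenerate, hence definite.

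It remains to treat a real ample class $\omega$. We use induction on $\dim Y$. Write $\omega=\sum c_aY_a$, with $c_a>0$ and smooth ample hypersurfaces $Y_a$. Let $d=\dim Y-\delta$, and suppose that $u$ has degree $i<d/2$ and $\omega^{d-2i}u=0$. Each $u|_{Y_a}$ is primitive, and
\[
0=\sum_ac_a\,Q\big(u|_{Y_a},\ \omega^{d-1-2i}u|_{Y_a}\big).
\]
By induction $u|_{Y_a}=0$. So $Y_a\cdot u=0$, and $u=0$ by the rational case. Thus hard Lefschetz holds on the whole ample cone. The signatures are then constant on it.
\end{proof}

\subsection{The support theorem}
Fix a Lefschetz theory $N$ of level $\delta$. By an \emph{alteration} we mean a generically finite surjection from a smooth variety. By de Jong's theorem \cite[Theorem 4.1]{dJ}, every variety has an alteration on which the preimage of a given proper closed subset is a strict normal crossings divisor.

\begin{lem}\label{step}
Let $Y$ be a smooth variety, $L$ a nef divisor, and $\Theta$ a product of $e\ge0$ nef divisors. Let $y\in N^i(Y)$ satisfy $L\Theta y=0$, and suppose that $\nd(L)>2i+\delta+e$. Then $\Theta y$ is a sum of classes $f_*(\Theta y')$, where $f:D\to Y$ is a morphism from a smooth variety of dimension $\dim Y-1$, and $y'\in N^{i-1}(D)$ satisfies $L\Theta y'=0$.
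\end{lem}

\begin{proof}
We may assume $i\ge0$. Put $\nu=\nd(L)$ and $s=\dim Y-\nu$. Blow up the base locus of a general linear projection $Y\dashrightarrow\PP^s$. It suffices to treat the pull-back of $y$. So we may assume that $Y$ carries a nef divisor $H$ with $H^{s+1}=0$ and $L^\nu H^s>0$ (if $s=0$, then $H=0$). The divisor $L+H$ is nef and big, so $L+H=A+E$ with $A$ ample and $E$ effective.

Choose an alteration $\tau:Y'\to Y$ with $\tau^*E=\sum c_jD_j$, where $c_j>0$ and the $D_j$ are smooth. Consider the Lefschetz modules
\[
U=N(Y)/\ker\Theta,\qquad U'=N(Y')/\ker\Theta,\qquad U''=\bigoplus_jN(D_j)/\ker\Theta,
\]
with the form on the $j$-th summand multiplied by $c_j$. The first two have degree $d=\dim Y-\delta-e$, and our hypothesis says $2i+s<d$. The restriction $\rho:U'\to U''$ and its adjoint $\gamma$ satisfy $\gamma\rho=L+H-A$. We must show that $\tau_*\gamma$ maps $\ker L\cap U''^{\,i-1}$ onto $\ker L\cap U^i$.

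Apply the functor $U\mapsto U_{a,b}:=(U_{L,a})_{H,b}$, which kills the actions of $L$ and $H$. By Theorem \ref{quoted} and Lemma \ref{negative}, for the ample cone of $Y'$,
\[
U'_{a,b}=\gamma(U''_{a,b})+\ker A .
\]
The map $\tau_*:U'_{a,b}\to U_{a,b}$ is surjective, since $\tau_*\tau^*=\deg\tau$. As $A$ is ample on $Y$, it is injective on $U_{a,b}$ in degrees less than $(d-a-b)/2$. Hence $\tau_*\gamma$ maps onto $U_{a,b}$ in these degrees.

Filter $\ker L$ by the images of the powers of $L$. Then filter each quotient by the kernels and images of the powers of $H$. This gives a functorial finite filtration of $\ker L\cap U^i$ whose quotients are the spaces $U_{a,b}^{\,i-a-t}$, with $a\ge0$ and $0\le t\le b\le s$. For these indices, $2i+s<d$ implies $2(i-a-t)<d-a-b$. So $\tau_*\gamma$ is surjective on each quotient, and therefore surjective.
\end{proof}

\begin{prop}\label{support}
Let $X$ be smooth of dimension $n$, and let $W\to X$ be a morphism of varieties. Let $L$ be a nef divisor on $W$, and let $\Theta$ be a product of $e\ge0$ nef divisors on $W$. Fix $i$, and consider pairs $(Y,y)$ where $Y$ is a smooth variety over $W$ and
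\[
y\in N^{i-n+\dim Y}(Y),\qquad L\Theta y=0 .
\]
Let $[Y,y]\in N^{i+e}(X)$ be the push-forward of $\Theta y$. Then $[Y,y]$ is a sum of classes $[Z',y']$, where $Z'$ is an alteration of a subvariety $Z$ of the image of $Y$ in $W$, and
\begin{equation}\label{bad}
\nd(L|_Z)\le2i+\delta+e-2(n-\dim Z).
\end{equation}
\end{prop}

\begin{proof}
We use induction on $\dim Y$. Let $Z\subset W$ be the image of $Y$.

Suppose that $\dim Z<\dim Y$. Choose an alteration $Z'\to Z$, and an alteration $\tau:Y_1\to Y$ with a morphism $f:Y_1\to Z'$ over $W$. Then $y'=f_*\tau^*y/\deg\tau$ is killed by $L\Theta$, and $[Y,y]=[Z',y']$. So induction applies.

Suppose that $\dim Z=\dim Y$. If \eqref{bad} holds, we are done. Otherwise apply Lemma \ref{step} and then induction.
\end{proof}

The first case of this proof, with $W=X$, $L=0$ and $e=0$, also shows the following.

\begin{rmk}\label{small}
A class in $N^i(X)$ which is pushed forward along a morphism with image of codimension $c>i$ is zero. Indeed, it comes from $N^{i-c}=0$ of an alteration of the image.
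\end{rmk}

\section{Proof of the main theorem}\label{sec proof}

All three parts of Theorem \ref{main} come from one statement.

\begin{thrm}\label{abstract}
Let $N$ be a Lefschetz theory of level $\delta$, and let $k=2m+\delta$. If {\rm(a), (b)} hold, then $\Omega:N^m(X)\to N^{m+r}(X)$ is bijective. If {\rm(c)} holds as well, then
\[
(-1)^mQ(u,\Omega u)>0\qquad\text{for }0\ne u\in N^m(X)\text{ with }\Omega Mu=0 .
\]
\end{thrm}

Assume (a) and (b). Choose an alteration $\tilde X\to\bar X$, and let $g:\tilde X\to X$ be the composite. Put $\Theta=P_1\cdots P_r$, and let $A$ be any ample divisor on $X$.

\begin{rmk}\label{lower}
Let $m\ge1$, and let $M$ satisfy (c), as any ample divisor does. Regard $M$ as its own nef part. Then $(L_1,\dots,L_r,M,M)$ satisfies (a) and (b) for $(k-2,m-1)$, with the same $\bar X$. For a subset containing some $L_i$ this follows from (b), and for the other subsets from (c).
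\end{rmk}

\begin{lem}\label{vanish}
If $y\in N^m(\tilde X)$ and $\Theta y=0$, then $g_*y=0$.
\end{lem}

\begin{proof}
We may assume that $r\ge1$ and, after scaling, that the $P_i$ are line bundles. Following Bloch--Gieseker \cite{BG}, we pass to $W=\PP(\bigoplus P_i)$ over $\bar X$, with its nef tautological class $\zeta$. Let $Y=W\times_{\bar X}\tilde X$.

The relation $\prod(\zeta-P_i)=0$ can be written as $\zeta\,\phi(\zeta)=\pm\Theta$, with $\phi$ monic of degree $r-1$. So the class $\phi(\zeta)y$ on $Y$ is killed by $\zeta$, and its push-forward to $\tilde X$ is $y$. By Proposition \ref{support} with $e=0$, $g_*y$ is a sum of push-forwards from alterations of subvarieties $Z\subset W$ with
\[
\nd(\zeta|_Z)\le k-2(n-\dim Z).
\]

Let $V\subset X$ be the image of such a $Z$, and let $c=\codim V$. Suppose that $c\le m$. By (a), $V$ lies in no $B_i$, so the image of $Z$ in $\bar X$ is $\bar V$. Lemma \ref{torus} and (b) give a set $I$ with $n-\dim Z=c-|I|+1$ and
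\[
\nd(\zeta|_Z)\ge k-2c+2|I|-1=k-2(n-\dim Z)+1 .
\]
This is a contradiction. So $c>m$, and $Z$ contributes zero by Remark \ref{small}.
\end{proof}

\begin{lem}\label{primitive}
If $y\in N^{m-1}(\tilde X)$ and $A\Theta y=0$, then $g_*(\omega\Theta y)=0$ for every divisor $\omega$ on $\tilde X$.
\end{lem}

\begin{proof}
For $J\subset[r]$, let $X_J$ be the main component of the fibre product over $X$ of the models of the $P_i$ with $i\notin J$. Thus $X_\emptyset=\bar X$ and $X_{[r]}=X$. Put $\Theta_J=\prod_{i\notin J}P_i$ and $B_\emptyset=X$.

\textbf{Claim.} Let $Y$ be a smooth variety over $X_J$, whose image in $X$ lies in $B_J$ and has codimension greater than $|J|$. Let $z\in N^{m+|J|-n+\dim Y}(Y)$ satisfy $A\Theta_Jz=0$. Then the push-forward of $\Theta_Jz$ to $X$ is zero.

\textbf{Proof of the Claim.} We use descending induction on $|J|$. Apply Proposition \ref{support} with $W=X_J$, $L=A$, $i=m+|J|$ and $e=r-|J|$. We may then assume that $Y$ is an alteration of some $Z\subset X_J$ whose image $V\subset X$ satisfies
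\[
\dim V=\nd(A|_Z)\le n+|J|-2(n-\dim Z).
\]
If $\dim Z=\dim V$, this says $\codim V\le|J|$, which is excluded. So $Z$ is contracted, and hence $V\subset B_i$ for some $i\notin J$. By (a), $\codim V>|J|+1$. The Claim for $J\cup\{i\}$, applied to $P_iz$, gives the result.

We return to the lemma. On $\tilde X$ we have $\nd(A)=n>2(m-1)+\delta+r$. By Lemma \ref{step}, $\Theta y$ is a sum of push-forwards of classes $\Theta y'$ from varieties of dimension $n-1$, with $A\Theta y'=0$. Apply the Claim with $J=\emptyset$ to each $\omega y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abstract}]
We first treat $M=A$. Let $u\in N^m(X)$ satisfy $\Omega Au=0$, and put $v=g^*u$.

\textbf{Step 1.} We show that
\begin{equation}\label{transfer}
A\Theta v=0,\qquad Q(v,\Theta v)=\deg(g)\,Q(u,\Omega u).
\end{equation}
Write $P_i=g^*L_i-F_i$ on $\tilde X$. Then $\Theta-g^*\Omega$ is a sum of terms $\pm F^I\prod_{i\notin I}g^*L_i$ with $I\neq\emptyset$. Here $F^I=\prod_{i\in I}F_i$ is represented by a cycle supported over $B_I$. Since $\codim B_I>|I|$, we have $g_*F^I=0$. This gives the second formula.

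The class $\alpha=Au\prod_{i\notin I}L_i$ has degree $m+r-|I|+1$. If $V'$ is an alteration of a subvariety of $B_I$, then by (a) the module $N(V')$ has degree at most
\[
n-|I|-m-\delta=m+r-|I| .
\]
So $\alpha$ pulls back to zero on $V'$. Each component of $F^I$ has an alteration which maps to such a $V'$ over $X$. Hence $F^I\cdot g^*\alpha=0$, and the first formula follows.

\textbf{Step 2.} The Lefschetz module $U=N(\tilde X)/\ker\Theta$ has degree $2m$, and so does
\[
U_{A,0}=\ker A/(\ker A\cap\im A).
\]
By \eqref{transfer}, $v$ defines a class in $U_{A,0}^m$. Let $\omega$ be an ample divisor on $\tilde X$. If $y\in N^{m-1}(\tilde X)$ and $A\Theta y=0$, then Lemma \ref{primitive} gives
\[
Q(\omega v,\Theta y)=Q(u,g_*(\omega\Theta y))=0 .
\]
By duality, $\omega v=0$ in $U_{A,0}$, so $v$ is primitive there. Theorem \ref{quoted} and \eqref{transfer} yield $(-1)^mQ(u,\Omega u)\ge0$.

If equality holds, then $v=0$ in $U_{A,0}$. So $v=v_0+Av_1$ with $\Theta v_0=0$ and $v_1\in N^{m-1}(\tilde X)$. Lemma \ref{vanish} gives $g_*v_0=0$. Moreover $\Theta A^2v_1=A\Theta v=0$, so Lemma \ref{vanish} and Remark \ref{lower} give $g_*v_1=0$. Thus $\deg(g)\,u=g_*v=0$.

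This proves the strict inequality for ample $M$. In particular, $\Omega u=0$ forces $u=0$. So $\Omega$ is bijective, by duality.

\textbf{Step 3.} Now let $M$ satisfy (c). By Remark \ref{lower} and Step 2, the map $\Omega M^2:N^{m-1}(X)\to N^{m+r+1}(X)$ is bijective; if $m=0$, both spaces vanish. Hence
\[
N^m(X)=\ker(\Omega M)\oplus M\,N^{m-1}(X).
\]
This sum is orthogonal for the nondegenerate form $Q(\cdot,\Omega\,\cdot)$, so the form is nondegenerate on $\ker(\Omega M)$.

The map $\Omega M:N^m(X)\to N^{m+r+1}(X)$ is surjective. Its kernel is therefore the limit of the kernels of $\Omega(M+\epsilon A)$, as the rational number $\epsilon>0$ tends to $0$. On those kernels $(-1)^mQ(\cdot,\Omega\,\cdot)$ is positive, by Step 2. So on $\ker(\Omega M)$ it is positive semidefinite and nondegenerate, hence positive definite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For (3), we may assume $p\ge q$ by conjugation. Apply Theorem \ref{abstract} to the theory \eqref{hodge} with $\delta=p-q$.

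For (2), use $N_{S,0}$ with $S$ a point. On algebraic classes $Q$ is the intersection pairing, since $\chi$ fixes $\QQ$. This gives the inequality. If equality holds, then $v$ lies in the radical of $Q$, so it is numerically trivial. The converse is clear.

For (1), consider the endomorphism $\psi=(A^r)^{-1}\Omega$ of $H^k(X)$. Take $S=X$, and let $b$ range over the integers $0\le b\le k$ with $b\equiv k \pmod 2$. The inverse of $A^r$ is given by a rational polynomial in $A$ and $\Lambda_A$. So $\psi$ acts on $\tilde N^m(X)$ and on $N_{X,b}^m(X)$. On the latter it is invertible, by Theorem \ref{abstract}. Choose $F\in\RR[z]$ with $F(0)\ne0$ such that $F(\psi)$ vanishes on all the spaces $N^m_{X,b}(X)$.

Take the K\"unneth components of the diagonal in $H^k\otimes H^{2n-k}$ and in $H^{2n-k}\otimes H^k$, and apply the Lefschetz decomposition to the second factor. The resulting classes
\[
e_b\in H^k\otimes\prim^b,\qquad e_b'\in H^{2n-k}\otimes\prim^b
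\]
are motivated. After adjusting their signs, the Lefschetz trace formula reads
\[
\tr(\psi^j)=\sum_b\tilde Q(\psi^je_b,e'_b)\qquad(j\ge0).
\]
These traces lie in $\EE$. By Newton's identities, so do the coefficients of the characteristic polynomial of $\psi$. Apply $\chi$ to this polynomial, and let $\lambda_1,\lambda_2,\ldots\in\CC$ be the roots of the result, with multiplicity. Then
\[
\sum_i\lambda_i^jF(\lambda_i)=\sum_bQ\big(\psi^jF(\psi)e_b,e'_b\big)=0\qquad(j\ge0).
\]
By Vandermonde's determinant, $F(\lambda_i)=0$ for all $i$. So no $\lambda_i$ is zero, and $\chi(\det\psi)\ne0$. Hence $\det\psi\neq0$, and $\Omega$ is bijective on $\ell$-adic cohomology.
\end{proof}

\end{document}
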